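\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\CU}{\textsc{Two-Sets Cut-Uncut}}
\newcommand{\ND}{\textsc{Network Diversion}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dom}{dom}

\title{Two-sets cut-uncut on general graphs in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

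\begin{document}
\maketitle

\begin{abstract}
In \CU{} one seeks a smallest edge cut that separates two terminal sets $S$ and $T$ of an undirected graph and leaves each of them connected. With a constant number of terminals the problem is tractable on planar graphs, but it has been open whether it is NP-hard on general graphs. For every fixed $|S|+|T|$, we give a deterministic algorithm that solves it exactly on all graphs in time $N^{\Oh(\log^{10}N)}$, where $N$ is the size of the graph. Hence no fixed number of terminals makes the problem NP-hard, unless all of NP can be solved in quasi-polynomial time. The same follows for network diversion with any fixed number of prescribed edges. The algorithm rests on a structure theorem: an optimal cut splits into connected cells whose contact graph has bounded treewidth, and the connectivity needed inside each cell has a description of polylogarithmic length.
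\end{abstract}

\section{Introduction}

This paper is about minimum cuts that must preserve connectivity on both sides. Let $G=(V,E)$ be an undirected graph and let $S,T\subseteq V$ be disjoint. A partition $(A,B)$ of $V$ is a \emph{feasible cut} if one component of $G[A]$ contains $S$ and one component of $G[B]$ contains $T$. Its \emph{size} is the number of edges between $A$ and $B$.

\begin{center}
\fbox{\parbox{0.93\textwidth}{\CU\\[2pt]
\emph{Input:} A graph $G$ and disjoint nonempty terminal sets $S,T\subseteq V(G)$.\\
\emph{Task:} Find a feasible cut of minimum size, or report that there is none.}}
\end{center}

Two lines of research meet in this problem. The first is disjoint connectivity. For $|S|=|T|=2$, feasibility alone is the two disjoint paths problem. For any fixed number of terminals, feasibility can be decided in polynomial time by the algorithm of Robertson and Seymour~\cite{RS13}, which gives no control over the size of the cut.

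The second is \ND~\cite{Curet,CWN}, which asks for a smallest minimal $s$-$t$-cut through a prescribed edge. It reduces to two instances with $|S|=|T|=2$, and its complexity on undirected graphs is a long-standing question. Even for the three-terminal case $|S|=2$, $|T|=1$, studied by Duan and Xu~\cite{DX}, the best guarantee that we know from the literature for general graphs is a recent $\Oh(\sqrt n)$-approximation of Duan~\cite{Duan}.

Bentert, Drange, Fomin, Golovach, and Korhonen~\cite{BDFGK} introduced \CU{} and solved it on planar graphs in randomized time $2^{|S|+|T|}n^{\Oh(1)}$. They also showed that on general graphs it is W[1]-hard parameterized by the number of terminals. This leaves open what happens when that number is fixed. Bentert, Fomin, Hauser, and Saurabh~\cite{BFHS} classified the problem for most standard parameters, and list ``XP or para-NP-hard'' for the number of terminals as one of three unresolved cases. Our main result excludes the second alternative under a standard assumption. We write $N=|V|+|E|$.

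\begin{theorem}\label{thm:main}
For every fixed $\tau$, there is a deterministic algorithm that solves \CU{} on arbitrary undirected multigraphs with $|S|+|T|\le\tau$ in time $2^{\Oh(\log^{11}N)}$.
\end{theorem}

Throughout the paper, constants hidden by $\Oh(\cdot)$ may depend on $\tau$. By Theorem~\ref{thm:main}, neither \CU{} with a fixed number of terminals nor \ND{} is NP-hard, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} n})$. We do not obtain polynomial time, so membership in XP remains open.

The planar algorithm of~\cite{BDFGK} views a solution as a cycle in the dual graph. Our main tool is a substitute for this view in general graphs.

\begin{theorem}\label{thm:structure}
Given a connected multigraph $G$, one can compute in polynomial time a list of spanning trees with the following property. If $|S|+|T|\le\tau$, then every minimum feasible cut $(A,B)$ can be refined to a partition of $V$ into connected \emph{cells} such that
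\begin{itemize}
\item[(i)] contracting the cells, and discarding loops and parallel edges, turns $G[A]$ and $G[B]$ into trees and $G$ into a graph of treewidth $\Oh(1)$;
\item[(ii)] each cell has a connected subset, its \emph{core}, that is a union of $\Oh(\log^3N)$ paths of listed trees. The cores contain all terminals, and adjacent cells on the same side have adjacent cores.
\end{itemize}
\end{theorem}

\medskip\noindent\textbf{Related work.}
Cut-uncut problems are fixed-parameter tractable in the size of the cut~\cite{CCHPP}. Bentert, Drange, Fomin, and Simonnes~\cite{BDFS} gave a fast deterministic algorithm for planar \ND. Fomin, Golovach, Lokshtanov, and Saurabh~\cite{FGLS} studied smallest circuits through prescribed elements of regular matroids. The cographic case of their problem is covered by Section~\ref{sec:applications}.

We use several ideas from elsewhere. The trees in Theorem~\ref{thm:structure} are R\"acke's low-congestion trees~\cite{Racke}, in the spanning-tree form of Andersen and Feige~\cite{AF}. Describing an exact cut through a tree that crosses it rarely goes back to Karger~\cite{Karger}. The closest work in method is the algorithm of Zhao and Xiao~\cite{ZX} for minimum-sum disjoint paths. We follow their plan of bounding the interaction within an optimum by the vital linkage theorem and then reserving regions, defined by distances, for its parts. In our setting the cost is not additive along paths, and the parts may be joined by many edges, so both steps need different proofs. Recursion on balanced separators with short descriptions is a familiar source of quasi-polynomial algorithms; see, e.g.,~\cite{AW}.

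\medskip\noindent\textbf{Organization.}
After an outline of the proofs, Section~\ref{sec:prelim} collects notation and cited results. Section~\ref{sec:structure} proves Theorem~\ref{thm:structure} and one further structural lemma. Section~\ref{sec:algorithm} proves Theorem~\ref{thm:main}. Section~\ref{sec:applications} gives applications, and Section~\ref{sec:conclusion} lists open problems.

\subsection{Outline of Theorems~\ref{thm:main} and~\ref{thm:structure}}

Think of an optimal cut as a coloring with two colors. Suppose that a terminal-free subset of $A$ sends far more edges to $B$ than to the rest of $A$. Recoloring it would shrink the cut, so it must separate $S$ in $G[A]$. Low-congestion trees show that every vertex lies in such a lopsided set, possibly containing terminals, whose radius is polylogarithmic when a whole tree path counts as one step. Packing these sets gives the cells. If the contact graph of the cells had large treewidth, the vital linkage theorem would let us reroute the connections and free some cells, which would again shrink the cut.

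The algorithm wants to guess a balanced separator of the contact graph and recurse. It can guess cores, but not entire cells. This causes two difficulties.

The first is to learn the colors of the separator. A minimum cut between the guessed cores may disagree with the optimum, because cores that we have not guessed also attract vertices. We stop this influence with \emph{plugs}: a polylogarithmic number of tree paths in a cell forces the correct color on a full cross-section of that cell. With plugs in place, one minimum cut is correct everywhere outside a few \emph{tubes}, which contain the unguessed cores.

The second is to assign the vertices to the two subproblems without knowing the tubes. We enclose each tube in a region that can be computed from one of its vertices. If a region reached a tube of the other subproblem, we would obtain a cheap connection between them. Such connections occur in only a few places, since otherwise they would give a shortcut in the optimum. We make the tubes short near these places and grow the regions in order of increasing scale.

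\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs.}
Graphs are undirected and may have parallel edges. We write $n=|V|$ and $m=|E|$. For disjoint $X,Y\subseteq V$, let $e(X,Y)$ be the number of edges between them. Let $\cut(X)$ be the set of edges leaving $X$, and let $d(X)=|\cut(X)|$. A vertex set is \emph{connected} if it is nonempty and induces a connected graph. Two sets \emph{touch} if they intersect or are joined by an edge. We identify paths and components with their vertex sets.

Both $d(X\cup Y)$ and $d(X\setminus Y)$ are at most $d(X)+d(Y)$, and every component $C$ of $G[X]$ has $d(C)\le d(X)$. The function $d$ is submodular. Hence, among the minimizers of $d$ lying between two given sets, there is a smallest one and a largest one, and a maximum flow computation finds them.

If the terminals meet several components of $G$, the instance is trivial. Components without terminals can be deleted. We therefore assume that $G$ is connected and loopless and that $m\ge2$. Then $d(X)\ge1$ for $\emptyset\ne X\ne V$. Both sides of a minimum feasible cut are connected, since a terminal-free component of one side could be moved to the other.

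\paragraph{Treewidth.}
We use three standard facts~\cite{book,RS5}. First, contracting disjoint connected sets of at most $s$ vertices each decreases treewidth plus one by a factor of at most $s$. Second, by the grid theorem, for every $w$ each graph of sufficiently large treewidth has a subgraph of maximum degree at most three and treewidth at least $w$. Third, if a graph has treewidth $w$ and $\cM$ is a set of its vertices, then after deleting at most $w+1$ vertices the rest splits into two nonadjacent parts, each containing at most $\frac23|\cM|$ members of $\cM$.

A \emph{linkage} is a family of vertex-disjoint paths. It is \emph{vital} if it covers all vertices and no other linkage has the same pairs of ends.

\begin{proposition}[Robertson and Seymour~\cite{RS21}]\label{prop:vital}
The treewidth of a graph with a vital linkage of at most $p$ paths is bounded by a function of $p$.
\end{proposition}

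\paragraph{Spanning trees.}
For an edge $e$ of a spanning tree $F$, let $\load_F(e)$ be the number of graph edges joining the two components of $F-e$.

\begin{proposition}[\cite{Racke,AF,AN}]\label{prop:trees}
There is an integer $\alpha=\Oh(\log^2m)$ with the following property. Given a connected multigraph $G'$ with at most $m$ edges, one can compute in deterministic polynomial time a list $\cF(G')$ of spanning trees such that every $X\subseteq V(G')$ has a tree $F\in\cF(G')$ with
\[\sum_{e\in F\cap\cut(X)}\load_F(e)\le\alpha\,d(X).\]
\end{proposition}

We say that such a tree \emph{suits} $X$. For completeness, we recall the standard derivation.

\begin{proof}
Abraham and Neiman~\cite{AN} compute, for positive edge lengths, a spanning tree of average stretch $s=\Oh(\log^2m)$; parallel edges are handled by subdivision. Let $G'$ have $m'\ge1$ edges. We choose $q=\lceil m'\ln(2m')\rceil$ trees in turn. Let $y_e$ be the total load of $e$ so far, let $\ell_e=(1+1/m')^{y_e}$, and let $\Lambda=\sum_e\ell_e$. Replace each edge $e$ by $\lceil m'\ell_e/\Lambda\rceil$ copies of length $\ell_e$. This gives at most $2m'$ edges, so a low-stretch tree $F$ satisfies
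\[\sum_{e\in F}\ell_e\load_F(e)=\sum_{uv\in E(G')}\operatorname{dist}_F(u,v)\le2s\Lambda.\]
Loads are at most $m'$, so adding $F$ multiplies $\Lambda$ by at most $1+4s/m'$. In the end $y_e/(2m')\le\ln m'+4sq/m'$, and thus $y_e\le(2+8s)q$. Summing over $\cut(X)$ and averaging over the trees proves the statement.
\end{proof}

A \emph{tree path} is a path, possibly a single vertex, in a tree of $\cF(G)$. An \emph{$h$-path} is a path of $G$ whose vertex sequence can be cut into at most $h$ consecutive tree paths. A vertex set is \emph{$h$-simple} if it is a union of at most $h$ tree paths. There are $m^{\Oh(h)}$ such paths and sets. Subpaths of $h$-paths are $h$-paths. If an $h$-path touches an $h'$-path, then their union contains an $(h+h')$-path from any vertex of the first to any vertex of the second.

\begin{lemma}\label{lem:layers}
Let $W\subseteq H\subseteq V$ and let $h\ge1$ be an integer. There is a set $W'$ with $W\subseteq W'\subseteq H$ and $e(W',H\setminus W')\le\alpha d(H)/h$ such that every vertex of $W'$ is joined to $W$ by an $h$-path in $G[W']$.
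\end{lemma}

\begin{proof}
Let $F$ suit $H$, and call the components of $F[H]$ \emph{fragments}. If an edge joins two fragments, then the path of $F$ between its ends uses an edge of $\cut(H)$. So there are at most $\alpha d(H)$ such edges. For $1\le i\le h$, let $W_i$ be the union of the fragments at distance less than $i$, in the adjacency graph of the fragments, from a fragment meeting $W$. The $h$ edge sets between $W_i$ and $H\setminus W_i$ are pairwise disjoint and consist of edges between fragments. Take $W'=W_i$ for the smallest of them.
\end{proof}

\section{The structure of optimal cuts}\label{sec:structure}

Fix a minimum feasible cut $(A,B)$, regard its sides as colors, and put $\eps=10^{-6}$. For $X\subseteq V$, let $\beta(X)$ and $\mu(X)$ count the bichromatic and the monochromatic edges of $\cut(X)$, respectively. Thus $d=\beta+\mu$, and $\beta$ is additive on subsets of one color. Recoloring a monochromatic set $X$ changes the size of the cut by $\mu(X)-\beta(X)$. All statements in this section are symmetric in the two colors.

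\subsection{Cells}

\begin{lemma}\label{lem:heavy}
There is an $M=\Oh(\log^3m)$ such that every vertex $v$ lies in a monochromatic set $H_v$ with $\mu(H_v)\le\frac\eps2\beta(H_v)$, each vertex of which is joined to $v$ by an $M$-path in $G[H_v]$.
\end{lemma}

\begin{proof}
Say $v\in A$. Put $h=\lceil6\alpha/\eps\rceil$, $p=\lceil\log_2m\rceil$, and $M=p(h+1)+1$. For $0\le i\le p$, let $U_i$ consist of the vertices joined to $v$ by an $(M-i(h+1))$-path in $G[A]$. These paths lie in $U_i$. Let $H_0=U_0$, and obtain $H_i\supseteq U_i$ by applying Lemma~\ref{lem:layers} to $U_i\subseteq H_{i-1}$.

For $i\ge1$, every vertex of $H_i$ is joined to $v$ by an $(M-i(h+1)+h)$-path in $G[H_i]$. Hence all its neighbors in $A$ lie in $U_{i-1}\subseteq H_{i-1}$, and $\mu(H_i)\le\eps d(H_{i-1})/6$. If $H_i$ is not as required, then $d(H_i)<(1+2/\eps)\mu(H_i)\le d(H_{i-1})/2$. This cannot happen for all $1\le i\le p$, because $d(H_0)\le m$ and $d(H_p)\ge1$.
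\end{proof}

\begin{lemma}\label{lem:cells}
There are a partition of $V$ into connected monochromatic \emph{cells}, a forest $\cT$ on the cells with one tree per color, and a connected \emph{core} inside each cell, such that:
\begin{itemize}
\item[(a)] Two cells of one color are adjacent in $G$ if and only if they are adjacent in $\cT$, and then their cores are adjacent in $G$.
\item[(b)] Every core is $\Oh(\log^3m)$-simple, and every terminal lies in a core.
\item[(c)] Apart from at most $2\tau$ \emph{special} cells, every cell $X$ is \emph{ordinary}: it contains no terminal, has degree two in $\cT$, and satisfies $\mu(X)\le\eps\beta(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
We partition $A$. Take a maximal family of pairwise disjoint sets $H_v\subseteq A\setminus S$, and add the singletons $\{v\}$ for $v\in S$. Call these sets \emph{seeds}, and call $v$ the \emph{center} in either case. By maximality, every vertex of $A$ starts an $M$-path in $G[A]$ whose last vertex, and no other, lies in a seed.

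A \emph{link} is a $2M$-path in $G[A]$ between two seeds with no inner vertex in a seed. The seeds reached from two adjacent vertices of $A$ are equal or linked. Since $G[A]$ is connected, we can choose links that form a spanning tree $\cS$ on the seeds.

Every nonterminal seed separates $S$ in $G[A]$, for otherwise recoloring it would give a smaller feasible cut. Hence all leaves of $\cS$ are terminals. Call a nonterminal seed of degree two in $\cS$ a \emph{gate}. At most $2|S|$ seeds are not gates, and their degrees sum to $\Oh(1)$. Moreover:
\begin{quote}
$(*)$ If a path of $G[A]$ joins two seeds and has no inner vertex in a seed, then no gate is an inner node of the path between them in $\cS$.
\end{quote}
Indeed, such a gate would not separate $S$.

Contract every edge of $\cS$ that has an end other than a gate. The nodes of the resulting tree are \emph{groups} of seeds. A \emph{gap} is a component of $G[A]$ minus the seeds. By $(*)$, two seeds in different groups that are adjacent to each other, or to a common gap, are gates that are adjacent in $\cS$. Such a gap is adjacent to no third seed: that seed would be adjacent in $\cS$ to one of the two gates, which would then violate $(*)$.

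If all seeds adjacent to a gap belong to one group, assign the gap to that group. Otherwise assign it to the group of the heavier of its two gates, comparing gates by $\beta$ and breaking ties by a fixed order. A cell is the union of the seeds and gaps of one group. Cells are connected, and their adjacency graph is the contracted tree. If $H$ and $H'$ are adjacent gates and $H$ is the lighter one, then every edge between their cells has an end in $H$. The number of these edges is therefore at most $\frac\eps2\min\{\beta(H),\beta(H')\}$. So (c) holds if we call a cell ordinary when its group is a single gate.

Finally, take all centers and all chosen links, and join each end of a chosen link to the center of its seed by an $M$-path inside that seed. The core of a cell consists of the vertices so taken that lie in the cell. A link within a group lies in one cell. A link between two groups lies in the cell of the heavier gate, except for one end. Thus cores are connected and (a) holds. Every group has $\Oh(1)$ seeds and incident links, which gives (b).
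\end{proof}

An \emph{interval} is a nonempty path of ordinary cells in $\cT$. We identify it with the union of its cells. An interval $I$ satisfies $\mu(I)\le\eps\beta(I)$ and $\beta(I)\ge1$, and deleting it splits its color class into exactly two components. If a set $\cK$ of cells contains all special cells, then the components of $\cT-\cK$ are intervals. There are fewer than $|\cK|$ of them, because they form the edges of a forest on $\cK$.

\begin{lemma}\label{lem:exchange}
\begin{itemize}
\item[(a)] If $C\subseteq V$ avoids all cores, then $\beta(C)\le\mu(C)$, and so $d(C)\le2\mu(C)$.
\item[(b)] Let $I\subseteq A$ be an interval, and let $C$ be a connected set that touches both components of $G[A\setminus I]$. If $T$ lies in one component of $G[B\setminus C]$, then $d(C)\ge\beta(I)/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The cores of one color form a connected set containing the terminals of that color. So recoloring $C\cap A$ keeps the cut feasible, and $\beta(C\cap A)\le\mu(C\cap A)$. The same holds for $C\cap B$. Add the two inequalities.

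(b) The set $(A\setminus I)\cup C$ is a side of a feasible cut. Hence $d(A)\le d(A\setminus I)+d(C)=d(A)-\beta(I)+\mu(I)+d(C)$.
\end{proof}

\subsection{The contact graph}

Let $\Gamma$ be the simple graph on the cells in which two cells are adjacent if an edge of $G$ joins them. Together with Lemma~\ref{lem:cells}, the next lemma proves Theorem~\ref{thm:structure}.

\begin{lemma}\label{lem:tw}
The treewidth of $\Gamma$ is bounded by a function of $\tau$.
\end{lemma}

\begin{proof}
Call the maximal intervals with at least four cells \emph{rails}. There are fewer than $2\tau$ rails, and they contain all but $\Oh(1)$ cells. Delete the other cells from $\Gamma$, cut each rail into \emph{blocks} of four to seven consecutive cells, and contract the blocks. If the treewidth of $\Gamma$ is large enough, the result has a subgraph of maximum degree at most three whose treewidth is as large as we wish. For each edge of this subgraph, choose one edge of $\Gamma$ that represents it. Every block has a cell incident with no chosen edge. Select one such cell per block and call it a \emph{buffer}.

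Take the graph formed by the rails and the chosen edges, and contract each maximal buffer-free subpath of a rail. Call the resulting simple graph $\Gamma'$. The contracted subpaths have at most twelve cells, so $\Gamma'$ still has large treewidth. The rails form a spanning linkage of $\Gamma'$, and each has at least two vertices. By Proposition~\ref{prop:vital}, there is a different linkage with the same pairs of ends. It omits some rail edge.

In $\Gamma'$, every rail edge is incident with a buffer, and buffers are incident only with rail edges. If the new linkage visits a buffer, it uses all edges at that buffer. Thus every omitted rail edge is incident with an unvisited buffer. In particular, the set $\mathcal U$ of unvisited buffers is nonempty.

Give all cells on a new path the color of the rail with the same ends. Color the members of $\mathcal U$ independently and uniformly at random, and leave all other cells unchanged. The ends of each rail keep their color and remain connected in it, so the new cut is always feasible. A monochromatic edge of $G$ can become bichromatic only if it leaves a member of $\mathcal U$. At least $\frac12\sum_{X\in\mathcal U}\beta(X)$ bichromatic edges leave members of $\mathcal U$, and each becomes monochromatic with probability $\frac12$. The expected change in size is at most $\sum_{X\in\mathcal U}(\mu(X)-\beta(X)/4)<0$, a contradiction.
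\end{proof}

\subsection{Plugs}

The two \emph{ends} of an ordinary cell $H$ are the sets of its vertices adjacent to its first and to its second neighbor in $\cT$. A path of $G[H]$ from one end to the other \emph{crosses} $H$. The next lemma gives a simple set $K$ whose color forces the color of a set $X$ meeting all such paths.

\begin{lemma}\label{lem:plug}
Every ordinary cell $H$ has subsets $K\subseteq X\subseteq H$, where $K$ is $\Oh(\log^6m)$-simple and contains the core of $H$, such that
\begin{itemize}
\item[(P1)] $X$ meets every path that crosses $H$;
\item[(P2)] $e(C,V\setminus X)<e(C,X\setminus C)$ for every nonempty $C\subseteq X\setminus K$;
\item[(P3)] $d(X)\le d(H)$.
\end{itemize}
\end{lemma}

We call $X$ the \emph{plug} of $H$ and $K$ its \emph{key}.

\begin{proof}
Say $H\subseteq A$, and put $b=\beta(H)$. For $K\subseteq H$, let $\cl(K)$ be the smallest minimizer of $d$ among the sets between $K$ and $H$. By submodularity, $K\subseteq K'$ implies $\cl(K)\subseteq\cl(K')$. The set $X=\cl(K)$ satisfies (P3), and (P2) restates that $d(X\setminus C)>d(X)$. It remains to choose $K$ so that (P1) holds. We define levels along $H$, pick one level, and enlarge $K$ in rounds until its closure contains this level.

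\medskip\noindent\emph{Levels.}
Let $H^-$ and $H^+$ be the ends of $H$. For $v\in H$, let $\varphi(v)$ be the minimum of $d(C)$ over the connected sets $C\subseteq H$ that contain $v$ and meet $H^-$. By Lemma~\ref{lem:exchange}(b), $\varphi\ge b/2$ on $H^+$. Let $\spn(v)$ be the real interval $[a,\varphi(v)]$, where $a=0$ if $v\in H^-$, and otherwise $a$ is the minimum of $\varphi$ over $v$ and its neighbors in $H$. Adjacent vertices of $H$ have intersecting spans. So for connected $C\subseteq H$, the union $\spn(C)$ of the spans of its vertices is a real interval. Its length satisfies
\begin{equation}\label{eq:span}
|\spn(C)|\le d(C).
\end{equation}
Indeed, if $C$ meets $H^-$, then $\varphi\le d(C)$ on $C$. Otherwise the left end of $\spn(C)$ is $\varphi(u)$ for some $u$ touching $C$. Adding $C$ to the set that defines $\varphi(u)$ shows that $\varphi\le\varphi(u)+d(C)$ on $C$.

There is a $\theta\in[b/8,3b/8]$ such that
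\begin{equation}\label{eq:theta}
\beta(\{v\in H:|\varphi(v)-\theta|<r\})\le32r\qquad\text{for all }r>0.
\end{equation}
To see this, place mass $\beta(\{v\})$ at $\varphi(v)$ for each $v\in H$; the total mass is $b$. If no $\theta$ works, then $[b/8,3b/8]$ is covered by open intervals whose mass exceeds $16$ times their length. A minimal finite subcover covers each point at most twice, so its masses sum to at most $2b$. They also sum to more than $16\cdot b/4$, a contradiction.

\medskip\noindent\emph{The invariant.}
For $r=b/8,b/16,\dots$ we construct a set $K\subseteq H$ containing the core, with $X=\cl(K)$, and a set $R\subseteq H\setminus X$ such that
\begin{itemize}
\item[(i)] $R$ contains every $v\in H\setminus X$ whose span meets $(\theta-r,\theta+r)$;
\item[(ii)] $\beta(R)\le64r$, and $\sigma:=e(R,A\setminus(X\cup R))\le8\eps r$.
\end{itemize}
For $r=b/8$, let $K$ be the core and $R=H\setminus X$.

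For $Y\subseteq R$, put $g(Y)=d(X\cup Y)-d(X)=d(Y)-2e(X,Y)$. This function is nonnegative and submodular, and hence subadditive. We have $g(R)=\beta(R)+\sigma-e(X,R)\ge0$, and Lemma~\ref{lem:exchange}(a) gives $\beta(R)\le\sigma+e(X,R)$. Thus (ii) alone implies
\begin{equation}\label{eq:bounds}
e(X,R)\le65r,\qquad d(R)\le130r,\qquad g(R)\le2\sigma\le16\eps r.
\end{equation}

\medskip\noindent\emph{Hitting the long paths.}
Let $h=\lceil33\alpha/\eps\rceil$. A \emph{candidate} is an $h$-path $Z$ in $G[R]$ with $|\spn(Z)|\ge r/2$. Let $Y_Z$ be the smallest minimizer of $g$ among the sets between $Z$ and $R$. Then $g(Y_Z)\le16\eps r$.

We show that among any $p=600$ candidates $Z_1,\dots,Z_p$, some $Y_{Z_j}$ meets some $Z_i$ with $i\ne j$. Suppose not, and define
\[U=\bigcup_jY_{Z_j},\qquad U_i=\bigcup_{j\ne i}Y_{Z_j},\qquad P_i=U\setminus U_i,\qquad U_0=U\setminus\bigcup_iP_i.\]
The sets $P_i\supseteq Z_i$ are pairwise disjoint. Applying~\eqref{eq:span} to the component of $G[P_i]$ that contains $Z_i$ gives $d(P_i)\ge r/2$. Put $\gamma=2\sum_{i<j}e(P_i,P_j)$. Counting edges gives
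\[\sum_{i=1}^pd(P_i)=d(U\setminus U_0)+\gamma,\qquad \sum_{i=1}^pg(U_i)=(p-1)g(U)+g(U_0)+\gamma.\]
Therefore
\begin{align*}
300r\le\sum_{i=1}^pd(P_i)&\le d(U)+d(U_0)+\gamma\le4e(X,R)+g(U)+g(U_0)+\gamma\\
&\le260r+\sum_{i=1}^pg(U_i)\le260r+16p^2\eps r<266r,
\end{align*}
a contradiction.

Draw an arc from $Z$ to $Z'\ne Z$ if $Y_Z$ meets $Z'$. On any $\nu\ge1$ candidates, the underlying graph has no independent set of size $p$. By Tur\'an's theorem its average degree is at least $\nu/p-1$. So for one of these candidates $Z$, the set $Y_Z$ meets at least $\nu/(2p)$ of them, counting $Z$ itself. There are $m^{\Oh(h)}$ candidates. We can thus greedily select $\Oh(h\log m)$ of them whose sets $Y_Z$ together meet all candidates.

Add the selected paths to $K$ to obtain $K'$, and let $X'=\cl(K')\supseteq X$. For a selected $Z$ we have $d(X\cup Y_Z\cup X')\ge d(X')$. Submodularity then gives $g(Y_Z\cap X')\le g(Y_Z)$, so $Y_Z\subseteq X'$. Consequently, $R'=R\setminus X'$ contains no candidate. The pair $X',R'$ still satisfies (i) and (ii) for $r$, so $d(R')\le130r$.

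\medskip\noindent\emph{Halving the scale.}
Let $W$ consist of the vertices of $R'$ whose span meets $(\theta-r/2,\theta+r/2)$. Lemma~\ref{lem:layers} gives $W\subseteq W'\subseteq R'$ with $e(W',R'\setminus W')\le4\eps r$. Each $v\in W'$ is joined to $W$ by an $h$-path in $R'$, and this path is not a candidate. Hence $\spn(v)\subseteq(\theta-r,\theta+r)\subseteq(0,b/2)$.

By~\eqref{eq:theta}, it follows that $\beta(W')\le32r$. It also follows that $v$ lies in neither end of $H$. So all neighbors of $v$ in $A$ lie in $H$, and by (i) they lie in $X'\cup R'$. Thus $e(W',A\setminus(X'\cup W'))\le4\eps r$, and $K',X',W'$ satisfy the invariant for $r/2$.

After $\Oh(\log m)$ rounds we have $130r<1$, and~\eqref{eq:bounds} forces $R=\emptyset$. Then $X$ contains every vertex whose span contains $\theta$. The span of a crossing path contains $[0,b/2]$, so (P1) holds. In total we added $\Oh(h^2\log^2m)=\Oh(\log^6m)$ tree paths to the core.
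\end{proof}

\section{Two-Sets Cut-Uncut with a fixed number of terminals}\label{sec:algorithm}

We now prove Theorem~\ref{thm:main}. The algorithm outputs only feasible cuts, so in the analysis we may assume that one exists. Among the minimum feasible cuts, fix $(A,B)$ with $|A|$ maximum, and fix its cells, cores, plugs, and keys.

A \emph{colored separation} $(V_1,Y,V_2,\chi)$ is a partition of $V$ into three possibly empty sets with no edge between $V_1$ and $V_2$, together with a two-coloring $\chi$ of $Y$. The algorithm is based on the following lemma, which we prove in Section~\ref{sec:separators}.

\begin{lemma}\label{lem:separator}
One can compute in time $2^{\Oh(\log^{10}m)}$ a list of colored separations with the following property, for some $z=\Oh(\log^3m)$. For every set $\cM$ of cells, there are an entry $(V_1,Y,V_2,\chi)$ and a partition of all cells into $\cC_0,\cC_1,\cC_2$ such that
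\begin{itemize}
\item[(a)] $\chi$ agrees with $(A,B)$;
\item[(b)] $\cC_0$ contains all special cells, $|\cC_0|\le z$, and the cores of its cells lie in $Y$;
\item[(c)] for $i=1,2$, the cells of $\cC_i$ lie in $V_i$, and $|\cC_i\cap\cM|\le\frac23|\cM|$.
\end{itemize}
\end{lemma}

\subsection{The algorithm}

A \emph{task} $(U,\psi,\cD)$ consists of a set $U\subseteq V$, a coloring $\psi$ of a set $\dom\psi\subseteq V\setminus U$ that contains all neighbors of $U$ outside $U$, and a set $\cD$ of pairs of vertices of $\dom\psi$. A \emph{solution} is a coloring of $U$ under which every pair in $\cD$ is joined by a monochromatic path in $G[U\cup\dom\psi]$. Its \emph{cost} is the number of bichromatic edges with an end in $U$.

Let $q$ be the least integer with $(2/3)^qn<1$, and let $\Delta=(q+1)z$. A call on a task at depth $t$ works as follows.
\begin{enumerate}
\item If $\cD=\emptyset$, return a cheapest coloring of $U$, found by a minimum cut computation. Otherwise, if $t=q$, fail.
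\item For each listed $(V_1,Y,V_2,\chi)$, extend $\psi$ by $\chi$ on $Y\cap U$ to obtain $\psi'$, and put $U_i=U\cap V_i$. For all sets $\cD_1,\cD_2$ of at most $\Delta$ pairs in $\dom\psi'$, call $(U_1,\psi',\cD_1)$ and $(U_2,\psi',\cD_2)$ at depth $t+1$. If both succeed, combine their results with $\psi'$ into a coloring of $U$.
\item Return a cheapest of these colorings that is a solution, and fail if there is none.
\end{enumerate}
The algorithm calls $(V\setminus Y,\chi,\cD)$ at depth $0$ for every entry of the list and every set $\cD$ of at most $\Delta$ pairs in $Y$. Among the resulting colorings of $V$, it outputs a smallest feasible cut. If there is none, it reports infeasibility.

Each call makes $2^{\Oh(\log^{10}m)}\cdot n^{\Oh(\Delta)}=2^{\Oh(\log^{10}m)}$ further calls, and the depth is $\Oh(\log m)$. So the running time is $2^{\Oh(\log^{11}m)}$.

For correctness, call a task \emph{faithful at depth $t$} if $\psi$ agrees with $(A,B)$ and there are sets of cells $\cK,\cM$ such that
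\begin{itemize}
\item $\cK$ contains all special cells, its cores lie in $\dom\psi$, and $|\cK|\le(t+1)z$;
\item $\cM$ is a union of components of $\cT-\cK$, its cores lie in $U\cup\dom\psi$, and $|\cM|\le(2/3)^tn$;
\item $\cD$ consists of one pair for each component in $\cM$, with one vertex from the core of each of the two neighbors of that component in $\cK$.
\end{itemize}
We show by downward induction on $t$ that the call on a faithful task returns a solution that costs no more than the coloring of $U$ by $(A,B)$. This is clear if $\cM=\emptyset$, which includes the case $t=q$.

Otherwise consider the entry that Lemma~\ref{lem:separator} provides for $\cM$. Put $\cK'=\cK\cup(\cC_0\cap\cM)$ and $\cM_i=\cC_i\cap\cM$. The cores of $\cK'$ lie in $\dom\psi'$, and those of $\cM_i$ lie in $U_i\cup\dom\psi'$. No edge joins $V_1$ and $V_2$, so each $\cM_i$ is a union of components of $\cT-\cK'$. There are fewer than $|\cK'|\le\Delta$ such components. Hence both subtasks are faithful at depth $t+1$ for a suitable choice of $\cD_1,\cD_2$.

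The two returned solutions combine to a solution of the original task. Indeed, along an interval of $\cM$ and its two neighbors, the cores of the cells in $\cK'$ are connected and correctly colored. Consecutive ones are either adjacent or contain a pair of $\cD_1\cup\cD_2$. No edge joins $U_1$ and $U_2$, so the combined cost is the sum of the two costs and a term determined by $\psi'$. The same decomposition holds for $(A,B)$, which completes the induction.

Finally, take the entry provided for $\cM=\emptyset$. For a suitable $\cD$, the task $(V\setminus Y,\chi,\cD)$ is faithful at depth $0$, with $\cK$ the set of special cells and $\cM$ the set of ordinary cells. Any solution connects all special cores of each color, and these contain the terminals. So the returned coloring is a feasible cut of size at most $d(A)$. This proves Theorem~\ref{thm:main}, given Lemma~\ref{lem:separator}.

\subsection{Proof of Lemma~\ref{lem:separator}}\label{sec:separators}

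Fix $\cM$. We first construct the required separation using our knowledge of $(A,B)$, and then check that it has a short description.

By Lemma~\ref{lem:tw}, there is a set $\Sigma$ of $\Oh(1)$ cells, containing all special cells, such that the other cells split into two \emph{parts} that are nonadjacent in $\Gamma$ and contain at most $\frac23|\cM|$ cells of $\cM$ each. The $\Oh(1)$ components of $\cT-\Sigma$ are called \emph{strands}. Each is an interval that lies in one part. A cell of a strand is \emph{deep} if it is not among the first three or the last three cells of that strand.

\paragraph{Cheap connections between the parts.}
A cell $x$ of a strand is \emph{$r$-exposed} if some connected set $C$ with $d(C)\le r$ avoids all cores, touches $x$, and touches a deep cell of the other part.

\begin{claim}\label{cl:exposed}
For every $r$, the $r$-exposed cells are covered by $\Oh(1)$ intervals, in each of which the cells other than the first and the last have total $\beta$-value at most $20r$.
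\end{claim}

\begin{proof}
Consider one strand $J$, say $J\subseteq A$, and an $r$-exposed cell $x$ of $J$ with witness $C$. Suppose first that $C$ touches a component of $G[A\setminus J]$. By Lemma~\ref{lem:exchange}(b), the cells strictly between that component and $x$ have total $\beta$-value at most $2r$. Two intervals cover all cells $x$ of this kind.

Now suppose that $C$ does not touch $A\setminus J$. Then the deep cell $y$ that it touches lies in a strand $J'\subseteq B$. Follow a path from $y$ to $x$ with inner vertices in $C$, and stop just before its first vertex in $A$. That first vertex belongs to $J$, and $J$ is not adjacent to $J'$. So the path has left $J'$ while staying in $B$. It has therefore crossed the three outermost cells $E_1,E_2,E_3$ at one end of $J'$, using only vertices of $C$ inside them. We call this end the \emph{exit} of $x$.

For $s\in\{1,2,3\}$, let $C'$ be a component of $G[C\cap E_s]$ that contains a path crossing $E_s$. By both parts of Lemma~\ref{lem:exchange},
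\[\beta(E_s)/2\le d(C')\le2\mu(C')\le2r+2\eps\beta(E_s).\]
Hence $d(E_s)\le5r$.

Call two cells of $J$ \emph{far} if the cells strictly between them have total $\beta$-value greater than $20r$. There are $\Oh(1)$ exits. So it suffices to show that no three pairwise far cells share an exit, since then two intervals per exit can be chosen greedily. Suppose that three such cells exist, with witnesses $C_1,C_2,C_3$. Lemma~\ref{lem:exchange}(b) yields:
\begin{quote}
$(\dagger)$ If a connected set $C^*$ with $d(C^*)\le10r$ contains two of the witnesses, then $T$ does not lie in one component of $G[B\setminus C^*]$.
\end{quote}

Call the components of the three graphs $G[E_s\setminus(C_1\cup C_2\cup C_3)]$ \emph{pieces}. Every piece $P$ has $d(P)\le8r$. The core of $E_s$ lies in a single piece $P_s$, and the other pieces avoid all cores. By $(\dagger)$, no two witnesses touch, and no piece other than $P_1,P_2,P_3$ touches two witnesses.

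Consequently, a path in $G[E_s]$ from a vertex of $C_i$ to $P_s$, stopped at its first vertex in $P_s$, uses before that vertex only $C_i$ and pieces touching $C_i$. Distinct pieces of $E_s$ are nonadjacent, so the path enters $P_s$ from $C_i$. In particular, $C^*=C_1\cup P_2\cup C_2$ is connected. It has $d(C^*)\le10r$, and the only core it meets is that of $E_2$.

The set $C_3\cap B$ contains a path from $E_1$ to $E_3$. As just shown, we can extend it inside $E_1$ and $E_3$ to $P_1$ and $P_3$ while avoiding $C^*$. This joins the cores of $E_1$ and $E_3$ in $G[B\setminus C^*]$. So $T$ lies in one component of that graph, contrary to $(\dagger)$.
\end{proof}

\paragraph{Runs and tubes.}
Put $L=12\alpha$. Mark the cells of $\Sigma$ and all cells of strands that are not deep. For each $r\in\{1,2,4,\dots\}$ with $r\le2m$, process every interval from Claim~\ref{cl:exposed} as follows. Mark its first and last cell. Then scan the cells between them, summing their $\beta$-values. Whenever the sum reaches $r/(2L)$, mark the current cell and reset the sum. This marks $\Oh(L)$ cells per interval. At the end, mark every component of the unmarked part of $\cT$ that has at most two cells.

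The components that remain unmarked are called \emph{runs}. There are $\Oh(L\log m)=\Oh(\log^3m)$ marked cells and fewer runs. Furthermore,
\begin{equation}\label{eq:runs}
\text{no cell of a run $I$ is $L\beta(I)$-exposed.}
\end{equation}
Otherwise let $r$ be the least power of two that is at least $\min\{L\beta(I),m\}$. The cell is then $r$-exposed, so $I$ lies inside an interval processed for $r$. This gives $\beta(I)<r/(2L)<\beta(I)$.

The first and the last cell of a run $I$ are its \emph{guards}. Delete their two plugs from $G[I]$. The component that contains the other cells of $I$ is the \emph{tube} $Q$ of $I$. By (P1) and (P3),
\begin{equation}\label{eq:tube}
\text{every monochromatic edge leaving $Q$ ends in one of these two plugs, and $d(Q)\le3\beta(I)$.}
\end{equation}
From now on, ``plug'' means the plug of a guard. The plugs are pairwise disjoint and disjoint from the tubes.

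Let $\cC_0$ consist of the marked cells and the guards, and let $\cC_1,\cC_2$ consist of the remaining cells of the two parts. Let $K$ be the union of the cores of the marked cells and the keys of the guards. Both $K\cap A$ and $K\cap B$ are $\Oh(\log^9m)$-simple. The set $K$ avoids the tubes, and every core lies in $K$ or in a tube.

\paragraph{Recovering the colors.}
Let $A_0$ be the largest minimizer of $d$ among the sets that contain $K\cap A$ and avoid $K\cap B$, and let $B_0=V\setminus A_0$.

\begin{claim}\label{cl:colors}
The cuts $(A_0,B_0)$ and $(A,B)$ agree outside the tubes.
\end{claim}

\begin{proof}
Let $X\subseteq A$ be a plug and let $C=X\setminus A_0$. Then $C$ avoids $K$. If $C\ne\emptyset$, then (P2) gives $d(A_0\cup C)-d(A_0)\le e(C,V\setminus X)-e(C,X\setminus C)<0$, which is impossible. The same argument applies to plugs in $B$. So the two cuts agree on all plugs.

Suppose that a component $C$ of $G[A\setminus A_0]$ has a vertex outside the tubes. Since $C$ avoids the plugs, \eqref{eq:tube} shows that it avoids the tubes. It also avoids $K$, and hence all cores. Every monochromatic edge leaving $C$ ends in $A_0$. By Lemma~\ref{lem:exchange}(a),
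\[d(A_0\cup C)-d(A_0)\le\beta(C)-\mu(C)\le0,\]
contrary to the choice of $A_0$.

Likewise, a component $C$ of $G[B\setminus B_0]$ with a vertex outside the tubes avoids $K$ and all cores. So $(A\cup C,B\setminus C)$ is feasible, and the maximality of $|A|$ gives $\beta(C)<\mu(C)$. Then $d(B_0\cup C)<d(B_0)$, again a contradiction.
\end{proof}

\paragraph{Enclosing the tubes.}
Number the runs $I_1,\dots,I_p$ so that the values $b_i=\beta(I_i)$ are nondecreasing, and let $Q_i$ be the tube of $I_i$. Two indices are \emph{opposite} if their runs lie in different parts.

\begin{claim}\label{cl:distance}
Let $C\subseteq V\setminus K$ and let $j,k$ be opposite. If some path from $Q_j$ to $Q_k$ has all its inner vertices in $C$ and outside the tubes, then $d(C)>3\alpha b_k$.
\end{claim}

\begin{proof}
The parts are nonadjacent, so the path has inner vertices. Delete the tubes from $G[C]$, and let $C'$ be the component that contains these inner vertices. It avoids all cores.

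A monochromatic edge leaving $C'$ either leaves $C$ or enters a tube. In the second case, by~\eqref{eq:tube}, it joins $C\cap X$ to $V\setminus X$ for some plug $X$. By (P2), there are at most $\sum_Xe(C\cap X,X\setminus C)\le d(C)$ such edges. Hence $\mu(C')\le2d(C)$, and Lemma~\ref{lem:exchange}(a) gives $d(C')\le4d(C)$.

The set $C'$ touches a cell of $I_k$ and a cell of $I_j$, and the latter is deep. By~\eqref{eq:runs}, $d(C')>Lb_k=12\alpha b_k$.
\end{proof}

We now define \emph{regions} $R_1,\dots,R_p\subseteq V\setminus K$, in this order, such that
\begin{equation}\label{eq:regions}
Q_i\subseteq R_i,\quad\text{and $R_i$ touches no tube $Q_k$ with $k$ opposite to $i$.}
\end{equation}
Let $Z_i$ consist of $K$ and all vertices that touch a region $R_j$ with $j<i$ opposite to $i$. By induction, $Q_i$ avoids $Z_i$. Obtain $G_i$ from $G$ by identifying $Z_i$ to a single root vertex and deleting loops. Choose a tree $F_i\in\cF(G_i)$ that suits $Q_i$, and a vertex $v_i\in Q_i$. For $e\in F_i$, let $D_e$ be the set of vertices below $e$. It is connected in $G$, avoids $Z_i$, and has $d(D_e)=\load_{F_i}(e)$.

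A \emph{chain} is a sequence of sets $D_e$ such that the first contains $v_i$, consecutive ones touch, and their $d$-values sum to at most $3\alpha b_i$. Let $R_i$ be the union of all sets that occur in chains. A shortest path computation finds $R_i$ from $Z_i$, $F_i$, $v_i$, and $b_i$.

To see that $Q_i\subseteq R_i$, consider the sets $D_e$ with $e\in F_i\cap\cut(Q_i)$. They cover $Q_i$, because the tree path from a vertex of $Q_i$ to the root must leave $Q_i$. Their $d$-values sum to at most $\alpha d(Q_i)\le3\alpha b_i$. Since $Q_i$ is connected, each of its vertices is reached by a chain of distinct such sets.

Suppose next that $R_i$ touches an opposite tube. Then so does the union $C\subseteq R_i$ of one chain. This set is connected, contains $v_i$, and has $d(C)\le3\alpha b_i$. Follow a path from $v_i$ through $C$ up to its first vertex in an opposite tube $Q_k$, and consider the subpath that starts at the last earlier vertex in a tube. Claim~\ref{cl:distance} gives $d(C)>3\alpha b_k$, so $k<i$. But then $Z_i$ contains every vertex that touches $R_k\supseteq Q_k$, while $C$ avoids $Z_i$. This contradiction proves~\eqref{eq:regions}.

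\paragraph{The separation.}
Let $V_1$ be the union of the regions of the first part. Let $Y$ consist of $K$ and the neighbors of $V_1$ outside $V_1$. Let $V_2=V\setminus(V_1\cup Y)$, and let $\chi$ be the restriction of $(A_0,B_0)$ to $Y$. By~\eqref{eq:regions}, the tubes of the first part lie in $V_1$ and those of the second part lie in $V_2$. This gives (c). It also shows that $Y$ avoids the tubes, so Claim~\ref{cl:colors} gives (a). Property (b) holds because $K\subseteq Y$.

This separation can be computed in polynomial time from the following data: the two $\Oh(\log^9m)$-simple sets $K\cap A$ and $K\cap B$, and, for each of the $\Oh(\log^3m)$ runs in order, its part, the vertex $v_i$, the integer $b_i\le m$, and the position of $F_i$ in $\cF(G_i)$. These data have $\Oh(\log^{10}m)$ bits. We enumerate all strings of that length, discard those for which the construction is undefined, and list the resulting colored separations. This proves Lemma~\ref{lem:separator} and completes the proof of Theorem~\ref{thm:main}.\qed

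\section{Applications}\label{sec:applications}

\subsection{Generalized Network Diversion}

In \textsc{Generalized Network Diversion}~\cite{BDFGK}, one is given a connected graph, vertices $s,t$, and an edge set $E_0$, and seeks a smallest minimal $s$-$t$-cut containing $E_0$. The case $|E_0|=1$ is \ND. Without $s$ and $t$, one obtains the problem of finding a smallest circuit through prescribed elements of a cographic matroid~\cite{FGLS}.

\begin{corollary}
For every fixed $|E_0|\ge1$, both problems can be solved on general graphs in deterministic time $2^{\Oh(\log^{11}N)}$.
\end{corollary}

\begin{proof}
A cut of a connected graph is minimal exactly when both sides are connected. Try all ways of putting one end of each edge of $E_0$ into $S$ and the other into $T$. Add $s$ to $S$ and $t$ to $T$ if they are given, and discard the choices with $S\cap T\ne\emptyset$. Every solution is a feasible cut for one of the choices. Conversely, a minimum feasible cut for any choice has connected sides, so it is a solution. Apply Theorem~\ref{thm:main} with $\tau=2|E_0|+2$.
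\end{proof}

\subsection{Weighted graphs}

\begin{corollary}
Fix the number of terminals. With positive integer edge weights at most $W$, \CU{} can be solved exactly in time $2^{\Oh(\log^{11}(NW))}$. With arbitrary positive rational weights and $0<\delta<1$, a $(1+\delta)$-approximation can be found in time $2^{\Oh(\log^{11}(N/\delta))}$ plus a polynomial in the input length.
\end{corollary}

\begin{proof}
For the first statement, replace weights by parallel edges. For the second, guess the largest weight $w$ in an optimal cut, so that $w\le\mathrm{OPT}\le mw$. Cap all weights at $2mw$ and round them up to multiples of $\delta w/m$. After scaling, they are integers of size $\Oh(m^2/\delta)$, and the first statement applies. The rounded optimum is at most $\mathrm{OPT}+\delta w<2mw$. So it uses no capped edge, and its true weight is at most $(1+\delta)\mathrm{OPT}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

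We have shown that \CU{} with any fixed number of terminals can be solved in deterministic quasi-polynomial time on general graphs. We made no attempt to optimize the exponent. Three questions remain.

\begin{enumerate}
\item Is the problem in XP parameterized by $|S|+|T|$? Better spanning trees alone would not give this, because our cores, keys, and regions each record a choice at every one of logarithmically many scales.
\item Is the treewidth in Lemma~\ref{lem:tw} polynomial in $\tau$? That lemma is our only use of the vital linkage theorem and the grid theorem.
\item Does quasi-polynomial solvability extend from cographic matroids to smallest circuits through a fixed number of elements in all regular matroids?
\end{enumerate}

\end{document}
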